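\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\bpf}{\noindent{\it Proof.~~}}
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}

\begin{document}

{\noindent\LARGE\bf Counterexamples to the noncommutative\\[1mm] Borsuk-Ulam conjecture}

\bigskip
\noindent\hrulefill
\medskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\footnotesize{\bf Abstract.}
Hopf-cyclic theory and the Chern-Galois character attach characteristic classes to free actions of compact quantum groups. The Borsuk-Ulam-type conjecture of Baum, D\k{a}browski and Hajac predicts that every such action shares a basic consequence of classical Chern-Weil theory: the algebra admits no equivariant morphism to its join with the quantum group. We disprove the conjecture in both its topological and its noncommutative form. It fails for the $p$-adic integers acting on a product of 3-spheres, for every non-trivial profinite group of finite cohomological dimension, and for a compact matrix quantum group, the dual of Thompson's group $T$. We determine exactly which compact abelian groups and which compact $p$-adic analytic groups satisfy it. We also construct a torsion-free profinite group that satisfies it for a $K$-theoretic reason.}

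\medskip
{\noindent\bf Contre-exemples \`a la conjecture de Borsuk-Ulam non commutative}

\smallskip
\noindent{\footnotesize{\bf R\'esum\'e.}
Nous r\'efutons la conjecture de type Borsuk-Ulam de Baum, D\k{a}browski et Hajac, sous sa forme topologique comme sous sa forme non commutative. Elle est en d\'efaut pour tout groupe profini non trivial de dimension cohomologique finie, ainsi que pour le dual du groupe $T$ de Thompson. Nous d\'eterminons les groupes compacts ab\'eliens et les groupes analytiques $p$-adiques compacts qui la v\'erifient. Nous construisons aussi un groupe profini sans torsion qui la v\'erifie gr\^ace \`a une obstruction de $K$-th\'eorie.}

\noindent\hrulefill
\bigskip

\noindent{\bf Version fran\c{c}aise abr\'eg\'ee.}

Un groupe quantique compact $(H,\Delta)$ a la {\em propri\'et\'e de Borsuk-Ulam} si aucune action libre sur une $C^*$-alg\`ebre unif\`ere $A$ n'admet de morphisme \'equivariant de $A$ dans le joint (\ref{join}). Selon la conjecture, tout groupe quantique compact non trivial aurait cette propri\'et\'e.

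\medskip
\noindent{\bf Th\'eor\`eme.} {\em Soit $G$ un groupe compact non trivial, ab\'elien ou analytique $p$-adique. Alors $G$ a la propri\'et\'e de Borsuk-Ulam si et seulement s'il n'est pas un groupe profini sans torsion. Le groupe quantique compact de matrices $C^*_r(T)$ ne l'a pas. Il existe en revanche un groupe profini sans torsion qui l'a.}

\section*{Introduction}

Hopf-cyclic theory with coefficients was set up in \cite{hkrs} as a source of computable invariants of $K$-theory, and Hopf-Galois extensions supplied some of its first coefficient modules. The two subjects have since been tied together by the computation of the relative cyclic homology of Hopf-Galois extensions \cite{js} and by the Chern-Galois character \cite{bh}. Since free actions of compact quantum groups are the $C^*$-algebraic form of Hopf-Galois extensions \cite{bdch}, one obtains characteristic classes of quantum principal bundles.

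For a non-trivial compact Lie group $G$, characteristic classes show that no free compact $G$-space is universal. Indeed, suitable classes are nilpotent on any one such space, but not on the classifying space. Baum, D\k{a}browski and Hajac \cite{bdh} conjectured that this phenomenon is completely general. In its topological form, their conjecture says that if a non-trivial compact group $G$ acts freely on a compact space $X$, then there is no equivariant map from the join $X*G$ to $X$. The antipodal action on a sphere gives the Borsuk-Ulam theorem. The noncommutative form, known as the type~1 conjecture, makes the corresponding claim for all non-trivial compact quantum groups and all unital $C^*$-algebras.

The conjecture is known for groups with torsion \cite{v,p}, for quantum groups with a non-trivial torsion character \cite{dhn}, and for locally trivial principal bundles \cite{cdt}. The last paper also relates it to Ageev's conjecture and to the weak Hilbert-Smith conjecture. The companion type~2 conjecture of \cite{bdh} was disproved in \cite{cp} by means of noncommutative algebras. Those examples leave the type~1 and topological conjectures untouched.

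The aim of this paper is to show that both remaining conjectures are false, and to locate where they fail. First we reduce the problem to finding null-homotopic equivariant self-maps. Then we construct such maps for the $p$-adic integers, and more generally for all profinite groups of finite cohomological dimension. Next we study the obstructions. This gives a complete answer for compact abelian groups and for compact $p$-adic analytic groups. It also shows that the absence of torsion does not by itself make a profinite group a counterexample. Finally, we pass to quantum groups, where the conjecture fails even for a compact matrix quantum group.

That $p$-adic obstructions die in deep finite covers is an old observation. It underlies the free $\Z_p$-actions on cell-like compacta announced by Bestvina and Edwards (see also \cite{y}). The related weakening of Borsuk-Ulam estimates for cyclic groups of large prime power order is studied in \cite{b}. Our step is to use a product of finite complexes rather than an inverse limit, so that the separate null-homotopies need not be compatible. The spaces so obtained are infinite-dimensional. Thus we do not decide Ageev's conjecture, and we make no claim about actions on manifolds.

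Throughout, compact spaces are Hausdorff and non-empty, and groups act on them continuously from the right. All $C^*$-algebras and $*$-homomorphisms are unital, and $\ot$ is the minimal tensor product. Square brackets denote the closed linear span. The coproduct $\Delta:H\to H\ot H$ of a compact quantum group is assumed to be injective, as it is for the reduced and the universal completion. We write $G^{*m}$ for the join of $m$ copies of $G$ with the diagonal action.

\section{Absorbing actions}

We begin by recalling the setting of \cite{bdh}. An {\em action} of a compact quantum group $(H,\Delta)$ on a $C^*$-algebra $A$ is an injective $*$-homomorphism $\delta:A\to A\ot H$ such that
\begin{equation}\label{act}
(\delta\ot\id)\delta=(\id\ot\Delta)\delta,\qquad [\delta(A)(1\ot H)]=A\ot H.
\end{equation}
The action is {\em free} if
\begin{equation}\label{free}
[(A\ot1)\delta(A)]=A\ot H.
\end{equation}
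The {\em equivariant join} is the algebra
\begin{equation}\label{join}
A\circledast^\delta H:=\{f\in C([0,1],A\ot H)\;|\;f(0)\in\C\ot H,\ f(1)\in\delta(A)\},
\end{equation}
with the action given pointwise by $\id\ot\Delta$.

\begin{definition}
A compact quantum group $(H,\Delta)$ has the {\em Borsuk-Ulam property} if there is no free action $\delta$ on a $C^*$-algebra $A$ admitting an equivariant $*$-homomorphism $A\to A\circledast^\delta H$. A compact group $G$ has this property if $C(G)$ does.
\end{definition}

\noindent
The type~1 conjecture asserts that every non-trivial compact quantum group has the Borsuk-Ulam property. For spaces, we use the following notion.

\begin{definition}
Let $G$ be a compact group. A compact $G$-space $X$ is {\em absorbing} if the action is free and there is an equivariant map $X\to X$ that is null-homotopic as a map of spaces.
\end{definition}

\noindent
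Absorbing spaces are precisely the counterexamples to the topological conjecture:

\begin{lemma}\label{abs}
A free compact $G$-space $X$ is absorbing if and only if there is an equivariant map $X*G\to X$. In this case, there are equivariant maps $G^{*m}\to X$ for all $m\geq1$.
\end{lemma}
\bpf
View $X*G$ as the quotient of $X\times[0,1]\times G$ in which $x$ is forgotten at $t=0$ and $g$ is forgotten at $t=1$. The inclusion $X\to X*G$ is equivariant and null-homotopic. Composing it with an equivariant map $X*G\to X$ shows that $X$ is absorbing.

Conversely, let $h_t:X\to X$ be a homotopy with $h_0$ constant and $h_1$ equivariant. Then
\[
(x,t,g)\longmapsto h_t(xg^{-1})g
\]
is equivariant. It is independent of $x$ at $t=0$ and equals $h_1(x)$ at $t=1$, so it descends to $X*G$. For the last claim, start with an orbit map $G\to X$ and use the compositions $G^{*m}*G\to X*G\to X$.
\epf

In the algebraic counterpart of this lemma, it is convenient to allow non-injective coactions.

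\begin{lemma}\label{alg}
Let $\delta:B\to B\ot H$ be a $*$-homomorphism satisfying (\ref{act}) and (\ref{free}) with $B\neq0$ in place of $A$. Let $h_t:B\to B$, $t\in[0,1]$, be a pointwise continuous path of $*$-homomorphisms such that $h_0(B)=\C$ and $\delta h_1=(h_1\ot\id)\delta$. Then $(H,\Delta)$ does not have the Borsuk-Ulam property.
\end{lemma}
\bpf
Put $A:=\delta(B)\subseteq B\ot H$, and let $q:B\to A$ be $\delta$ regarded as a surjection. The restriction $\delta_A$ of $\id\ot\Delta$ to $A$ is injective, and $\delta_Aq=(q\ot\id)\delta$. Applying the surjection $q\ot\id$ to the two density conditions, we see that $\delta_A$ is a free action on $A$.

For $a\in A\subseteq B\ot H$, set
\[
\Phi(a)(t):=(qh_t\ot\id)(a)\in A\ot H.
\]
This is continuous in $t$, and $\Phi(a)(0)\in\C\ot H$. At the other end,
\[
\Phi(qb)(1)=(q\ot\id)\delta(h_1b)=\delta_A(qh_1b).
\]
Thus $\Phi$ is a $*$-homomorphism from $A$ to $A\circledast^{\delta_A}H$. It is equivariant because it does not alter the last tensor factor, on which both actions are given by $\Delta$.
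\epf

For classical groups, the two conjectures are equivalent. The passage to characters used below is taken from \cite{p,cp,dhn}.

\begin{proposition}\label{equiv}
A compact group $G$ has the Borsuk-Ulam property if and only if there is no absorbing $G$-space. The class of compact groups admitting an absorbing space is closed under arbitrary products and under passing to closed subgroups.
\end{proposition}
\bpf
If $X$ is absorbing, apply Lemma~\ref{alg} to $B=C(X)$. Both density conditions follow from the Stone-Weierstrass theorem, the second one by freeness.

Conversely, let $\Phi:A\to A\circledast^\delta C(G)$ be equivariant, with $\delta$ free. Put $h_t(a):=(\id\ot\ev_e)(\Phi(a)(1\cdot t))$, that is, evaluate $\Phi(a)$ at $t$ and then at $e\in G$. Since $\delta$ is injective and coassociative, $(\id\ot\ev_e)\delta=\id$. Hence $\Phi(a)(1)=\delta(h_1(a))$, and $h_1$ is equivariant.

Furthermore, $h_0$ is a character, so the space $X$ of characters of $A$ is non-empty and compact. The group acts on $X$ by $xg:=(x\ot\ev_g)\delta$. If $xg=x$, then the characters $x\ot\ev_g$ and $x\ot\ev_e$ agree on $(A\ot1)\delta(A)$, so that $g=e$ by (\ref{free}). The homotopy $x\mapsto x\circ h_t$ now shows that $X$ is absorbing.

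Finally, an absorbing $G$-space is absorbing for every closed subgroup of $G$, and a product of absorbing $G_i$-spaces is an absorbing $\prod_iG_i$-space.
\epf

\section{Counterexamples among profinite groups}

Our first counterexample is completely explicit. Fix a prime $p$. For $k\geq1$, let $S_k$ be the unit sphere in $\C^2$, on which $g\in\Z_p$ acts as multiplication by $\exp(2\pi ig/p^k)$.

\begin{theorem}\label{zp}
The compact metrizable space $X:=\prod_{k\geq1}S_k$ is an absorbing $\Z_p$-space. Consequently, the topological conjecture and the type~1 conjecture of \cite{bdh} are false.
\end{theorem}
\bpf
A non-zero $g\in\Z_p$ has no fixed point on $S_k$ for large $k$, so the action on $X$ is free. The map
\[
S_{2k}\longrightarrow S_k,\qquad
(z_1,z_2)\longmapsto\frac{(z_1^{p^k},z_2^{p^k})}{\|(z_1^{p^k},z_2^{p^k})\|},
\]
is equivariant and has degree $p^{2k}$. On both spheres, the action factors through $\Z/p^{2k}$ and preserves orientation. On $S_{2k}$ this finite group acts freely.

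Choose a small closed ball in $S_{2k}$ whose $p^{2k}$ translates are disjoint. Change the map on this ball, relative to its boundary, by $-1\in\Z=\pi_3(S^3)$, and extend the change equivariantly. Every translate lowers the degree by one. We obtain an equivariant map $f_k:S_{2k}\to S_k$ of degree zero, which is null-homotopic by Hopf's theorem.

The map $X\to X$ given by $(x_k)_k\mapsto(f_k(x_{2k}))_k$ is equivariant. The null-homotopies of the maps $f_k$, applied coordinatewise, contract it to a constant.
\epf

The degree computation is an instance of a cohomological vanishing statement, and in this form it applies much more widely. Recall that a profinite group $G$ has {\em cohomological dimension at most $d$} if $H^i(G,M)=0$ for all $i>d$ and all discrete torsion $G$-modules $M$. In this case, $H^i(G,M)=0$ for all $i>d+1$ and all discrete $G$-modules $M$ \cite[I.3.2]{s1}.

\begin{theorem}\label{cd}
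Every profinite group of finite cohomological dimension admits an absorbing space. The same holds for every closed subgroup of a product of such groups.
\end{theorem}
\bpf
By Proposition~\ref{equiv}, it suffices to prove the first claim. Let $G$ have cohomological dimension at most $d$, and fix $n\geq\max(2,d+1)$. For an open normal subgroup $N$, put $E_N:=(G/N)^{*(n+1)}$. This is a finite $n$-dimensional $(n-1)$-connected complex whose simplices are freely permuted by $G/N$. We claim that there are an open normal subgroup $N'\subseteq N$ and a null-homotopic equivariant map $f_N:E_{N'}\to E_N$.

Put $M:=H_n(E_N,\Z)\cong\pi_n(E_N)$. The simplicial chain complex of $E_N$ gives an exact sequence
\begin{equation}\label{res}
0\longrightarrow M\longrightarrow C_n\longrightarrow\cdots\longrightarrow C_0\longrightarrow\Z\longrightarrow0
\end{equation}
in which the $C_i$ are free $\Z[G/N]$-modules. It defines a class $\kappa\in H^{n+1}(G/N,M)$. Since $n+1>d+1$, we have
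\[
\varinjlim_{N'}H^{n+1}(G/N',M)=H^{n+1}(G,M)=0.
\]
Hence there is an open normal subgroup $N'\subseteq N$ such that the inflation of $\kappa$ to $\Gamma:=G/N'$ vanishes.

Denote by primes the terms of (\ref{res}) for $E_{N'}$, and let $r:E_{N'}\to E_N$ be the natural map. Computing with the primed sequence, we get
\[
H^{n+1}(\Gamma,M)=\mathrm{Coker}\big(\mathrm{Hom}_\Gamma(C'_n,M)\to\mathrm{Hom}_\Gamma(M',M)\big).
\]
The inflation of $\kappa$ is represented by $r_*:M'\to M$. Therefore $r_*$ extends to a $\Gamma$-linear map $c:C'_n\to M$.

In each orbit of $n$-simplices of $E_{N'}$, choose one simplex $\sigma$. Change $r$ on $\sigma$, relative to its boundary, by $-c(\sigma)\in\pi_n(E_N)$, and extend the change equivariantly. The resulting map $f_N$ induces $r_*-c|_{M'}=0$ on $H_n$. Since $E_{N'}$ is homotopy equivalent to a wedge of $n$-spheres and $\pi_n(E_N)=H_n(E_N,\Z)$, the map $f_N$ is null-homotopic. This proves the claim.

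Now let $X:=\prod_NE_N$, with $N$ running over all open normal subgroups. The action on $X$ is free because these subgroups intersect trivially. The map $(x_N)_N\mapsto(f_N(x_{N'}))_N$ is equivariant and null-homotopic.
\epf

\noindent
The theorem covers all non-trivial free profinite groups and free pro-$p$ groups. Its hypothesis can be read off from the complexes of \cite{hkrs}. Let $\mathcal H$ be the Hopf algebra of locally constant functions $G\to\F_p$. A finite discrete $\F_p[G]$-module $M$, with $\mathcal H$ acting through the counit, is a stable anti-Yetter-Drinfeld module. The Hochschild cohomology of the cocyclic module $\{M\ot_{\mathcal H}\mathcal H^{\ot(n+1)}\}_{n}$ is $H^*(G,M)$. Thus the conjecture fails for $G$ as soon as all these Hochschild groups vanish above one fixed degree.

\section{Obstructions to absorption}

To see how far the counterexamples extend, we use line bundles. For a continuous character $\chi:G\to U(1)$, let $S(n\chi)$ be the unit sphere in $\C^n$, with $G$ acting through $\chi$.

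\begin{lemma}\label{sphere}
If $G$ admits an absorbing space, then for every character $\chi$ there is an $n$ such that equivariant maps $G^{*m}\to S(n\chi)$ exist for all $m$.
\end{lemma}
\bpf
Let $X$ be absorbing and $x\in X$. By freeness, $xg\mapsto\chi(g)$ is a well-defined continuous function on the orbit of $x$. Extend it to $F\in C(X)$, and put $f(y):=\int_GF(yg)\overline{\chi(g)}\,dg$. Then $f(yg)=f(y)\chi(g)$ and $f(x)=1$. By compactness, finitely many such functions have no common zero. After normalization, they define an equivariant map $X\to S(n\chi)$. Now apply Lemma~\ref{abs}.
\epf

The torsion case of the next statement is due to \cite{v,p}; compare also the reduction in \cite{cp}. We include the proof to make the classification below self-contained.

\begin{proposition}\label{pos}
A compact group has the Borsuk-Ulam property if it contains a non-trivial element of finite order, or if it is not totally disconnected.
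\end{proposition}
\bpf
A non-trivial compact connected group contains a non-trivial closed connected abelian subgroup \cite[Chapter~9]{hm}. By Proposition~\ref{equiv}, we may therefore assume that $G$ is either cyclic of prime order, or non-trivial, connected and abelian.

Suppose that $G$ admits an absorbing space, and choose a non-trivial character $\chi$. Lemma~\ref{sphere} gives an $n$ and an equivariant map $u:G^{*m}\to S(n\chi)$ with $m=2n+1$. Every neighbourhood of the identity contains a closed subgroup $N\subseteq\ker\chi$ such that $G/N$ is a Lie group. The group $N^m$ acts on $G^{*m}$ factorwise, and this action commutes with that of $G$.

For $N$ small enough, $u$ varies by less than $1$ along each $N^m$-orbit. Its average over $N^m$ then vanishes nowhere. Normalizing the average yields an equivariant map $(G/N)^{*m}\to S(n\chi)$.

The group $G/N$ is a torus or has prime order, so it contains a subgroup $C$ of prime order on which $\chi$ is injective. We obtain an equivariant map from the $(2n-1)$-connected complex $C^{*m}$ to a $(2n-1)$-dimensional sphere on which $C$ acts freely. This contradicts Dold's theorem \cite{d}.
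\epf

\begin{theorem}\label{class}
Let $G$ be a non-trivial compact group. Assume that $G$ is abelian, or that it has an open subgroup which is profinite of finite cohomological dimension. The latter holds if $G$ is $p$-adic analytic. Then $G$ has the Borsuk-Ulam property {\em if and only if} it is not a torsion-free profinite group.
\end{theorem}
\bpf
Compact $p$-adic analytic groups have open subgroups of finite cohomological dimension by \cite{l}. If $G$ is not a torsion-free profinite group, Proposition~\ref{pos} applies.

Suppose that $G$ is torsion-free and profinite. If it is abelian, then its Pontryagin dual is a divisible torsion group. Hence $G$ is a product of groups $\Z_p$, and Theorem~\ref{zp} applies together with Proposition~\ref{equiv}. In the other case, recall that a torsion-free profinite group has the same cohomological dimension as its open subgroups \cite{s2}. Thus Theorem~\ref{cd} applies.
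\epf

One might expect this dichotomy to hold for all compact groups. It does not, because $K$-theory provides a further obstruction.

\begin{lemma}\label{k}
Suppose that $G$ admits an absorbing space, and let $\chi$ be a character of $G$. Then there is an $n$ with the following property. For every finite conn. complex $M$ and every homomorphism $\rho:\pi_1(M)\to G$, the flat line bundle $L$ associated to $\chi\rho$ satisfies $(1-[L])^n=0$ in $K^0(M)$.
\end{lemma}
\bpf
Take $n$ from Lemma~\ref{sphere}. Put $\pi:=\pi_1(M)$ and $m:=\dim M+1$. The simplicial complex $\pi^{*m}$ is $(m-2)$-connected, so it receives an equivariant map from the universal cover $\widetilde M$. The composition
\[
\widetilde M\longrightar\pi^{*m}\longrightarrow G^{*m}\longrightarrow S(n\chi)
\]
is a nowhere vanishing section of $L^{\oplus n}$. The Koszul complex of this section is exact, whence $(1-[L])^n=\sum_i(-1)^i[\Lambda^i(L^{\oplus n})]=0$.
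\epf

To contradict this conclusion, we need manifolds on which such classes have large height and whose fundamental groups have torsion-free completions. We use the following known facts.

\begin{enumerate}
\item[(a)] For every closed connected oriented PL manifold $\Lambda$, strict hyperbolization gives a closed connected aspherical oriented PL manifold $M$ and a map $M\to\Lambda$ of degree $\pm1$ \cite{cd}. The group $\pi_1(M)$ is virtually compact special \cite{lr}.
\item[(b)] A virtually compact special group has the same cohomology with finite coefficients as its profinite completion \cite{mz}.
\item[(c)] Oriented PL manifolds are orientable for $K$-theory with $2$ inverted, by a theorem of Sullivan \cite[Chapter~5]{mm}.
\item[(d)] Every finite subgroup of a free profinite product of finitely many profinite groups is conjugate into one of the factors \cite{hr}.
\end{enumerate}

\begin{theorem}\label{exotic}
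There is a non-trivial torsion-free profinite group with the Borsuk-Ulam property.
\end{theorem}
\bpf
Fix an odd prime $p$, and let $j\geq1$. Put $R:=\Z[y]/(y^{p^j}-1)$ and $I:=(y-1)R$. The lens space $S^{2m+1}/(\Z/p^j)$ has $K^0=R/I^{m+1}$, with $y$ the flat line bundle of a faithful character \cite[\S2.7]{a}. The element $(1-y^{p^{j-1}})^j$ of $I$ is non-zero, and $\bigcap_mI^m=0$ because $\Z/p^j$ is a $p$-group. Choose $m$ so that this element survives in the finite $p$-group $I/I^{m+1}$, and call the resulting lens space $\Lambda_j$.

Let $f:M_j\to\Lambda_j$ be as in (a). By (c), there is a push-forward $f_!$ on $K^0\ot\Z[1/2]$. The composition $f_!f^*$ is multiplication by a class of invertible rank, hence by a unit. So $f^*$ is injective after inverting $2$. For $L_j:=f^*(y^{p^{j-1}})$, we conclude that
\begin{equation}\label{height}
(1-[L_j])^j\neq0\quad\mbox{in } K^0(M_j).
\end{equation}
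Let $P_j$ be the profinite completion of $\pi_1(M_j)$, and let $\theta_j:P_j\to\Z/p^j$ be induced by $f$. We fix $\Z/p\subseteq U(1)$ and choose the characters $y$ so that $L_j$ is associated to $\theta_j$ modulo $p$. By (a) and (b), $P_j$ has finite cohomological dimension, so it is torsion-free.

Now form the free profinite products
\[
G_k:=P_1\amalg\cdots\amalg P_k\amalg\Z/p^k,\qquad k\geq1.
\]
Define $G_{k+1}\to G_k$ to be the identity on $P_1,\ldots,P_k$, the map $\theta_{k+1}$ modulo $p^k$ on $P_{k+1}$, and reduction modulo $p^k$ on $\Z/p^{k+1}$. Put $G:=\varprojlim G_k$. By (d), an element of prime order in $G_{k+1}$ is conjugate into the subgroup of order $p$ of $\Z/p^{k+1}$. It therefore has trivial image in $G_k$. It follows that $G$ is torsion-free.

Let $\chi:G\to G_1\to\Z/p$ be given by $\theta_1$ on $P_1$ and by the identity on $\Z/p$. The inclusions $P_j\to G_k$ for $k\geq j$ define homomorphisms $\rho_j:\pi_1(M_j)\to G$, and $\chi\rho_j$ is $\theta_j$ modulo $p$. Since (\ref{height}) holds for every $j$, Lemma~\ref{k} shows that $G$ has no absorbing space.
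\epf

\noindent
By Theorem~\ref{cd}, this group has infinite cohomological dimension. We do not know an intrinsic description of the torsion-free profinite groups with the Borsuk-Ulam property.

\section{Counterexamples among compact matrix quantum groups}

Classical compact matrix groups are Lie groups, so they satisfy the conjecture by Proposition~\ref{pos}. One could thus hope to save the conjecture by assuming that the Hopf algebra is finitely generated. Free products show that this does not help.

\begin{theorem}\label{q}
Let $(H,\Delta)$ be a compact quantum group. Assume that $H$ is generated by $C^*$-subalgebras $C(G_i)$, $i\in J$, on which $\Delta$ restricts to the usual coproduct. If every compact group $G_i$ admits an absorbing space, then $(H,\Delta)$ does not have the Borsuk-Ulam property.
\end{theorem}
\bpf
Let $X_i$ be an absorbing $G_i$-space, and let $B$ be the full unital free product of the algebras $C(X_i)$. It has a character, so it is non-zero. The maps
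\[
C(X_i)\longrightarrow C(X_i)\ot C(G_i)\longrightarrow B\ot H
\]
induce a $*$-homomorphism $\delta:B\to B\ot H$. It is coassociative, as one checks on the generators.

To verify (\ref{free}), put $V:=[(B\ot1)\delta(B)]$. If $1\ot h\in V$, then
\[
(1\ot h)(b\ot1)\delta(c)=(b\ot1)(1\ot h)\delta(c)\in V\qquad(b,c\in B),
\]
so that $(1\ot h)V\subseteq V$. Hence $\{h\in H\;|\;1\ot h\in V\}$ is a closed subalgebra of $H$. It contains every $C(G_i)$ because $G_i$ acts freely on $X_i$, so it equals $H$. Thus $V=B\ot H$.

Similarly, put $W:=[\delta(B)(1\ot H)]$. If $b\ot1\in W$, then $W(b\ot1)\subseteq W$. Hence $\{b\in B\;|\;b\ot1\in W\}$ is a closed subalgebra containing every $C(X_i)$. This gives the density condition in (\ref{act}).

For each $i$, choose a homotopy on $X_i$ from a constant map to an equivariant map. The free product of the induced endomorphisms of the algebras $C(X_i)$ is a path $h_t:B\to B$. It is pointwise continuous, $h_0(B)=\C$, and $\delta h_1=(h_1\ot\id)\delta$, since all three properties can be checked on the generators. Lemma~\ref{alg} completes the proof.
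\epf

\begin{corollary}
Let $\Gamma$ be a non-trivial discrete group generated by subgroups of the form $\Z[1/p]/\Z$, where the prime $p$ may vary. Then the type~1 conjecture fails for $C^*_r(\Gamma)$ and for $C^*(\Gamma)$. In particular, it fails for the compact matrix quantum group $C^*_r(T)$, where $T$ is Thompson's group.
\end{corollary}
\bpf
In either completion, a subgroup $\Z[1/p]/\Z$ generates a copy of $C(\Z_p)$ with its usual coproduct. Hence Theorems~\ref{zp} and~\ref{q} apply.

Thompson's group $T$ is finitely presented and simple \cite{cfp}, and it contains the group $\Z[1/2]/\Z$ of dyadic rotations of the circle. By simplicity, the conjugates of this subgroup generate $T$. Finite generation makes $C^*_r(T)$ a compact matrix quantum group.
\epf

\noindent
A simple non-abelian group has no non-trivial characters, which is consistent with the positive result of \cite{dhn}. It would be interesting to know whether the conjecture already fails for the dual of a finite non-abelian simple group.

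\end{document}
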